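# The birth of a gas facet in the Aztec diamond and the sine-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-periodic Aztec diamond of size $n$ when its weights differ from the uniform ones by order $n^{-1/2}$. This is the window in which the gas facet appears. We prove that near the centre, on the scale $\sqrt n$, the height function converges to a non-Gaussian field. The limit is a saddle plus a free-fermion sine-Gordon field, in its fermionic form, whose complex mass has constant modulus and quadratic phase. Its correlations are governed by the unique decaying Green function of the corresponding Dirac operator, which we compute explicitly. The same one-parameter family of limits arises for a family of elliptic weights, which need not be periodic.

## 1 Introduction; main results

### 1.1 Background and overview

Call a point $x=(x_1,x_2)\in\mathbb Z^2$ *white* if $x_1$ is odd and $x_2$ is even, *black* if $x_1$ is even and $x_2$ is odd, and a *face* otherwise. Join each white point $w$ to the four black points $w+(\pm1,\pm1)$. The **Aztec diamond** of size $n$ is the subgraph spanned by the white and black points of $[0,2n]^2$. We sample a perfect matching with probability proportional to the product of its edge weights. For the **two-periodic weights** with parameter $a\in(0,1]$, the four edges around the face $(2k-1,2l-1)$ have weight $a$ if $k+l$ is even, and weight $1$ otherwise.

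Let $1_e$ indicate that the edge $e$ is in the matching. The **height function** $h_n$ is defined on faces, up to an additive constant. It increases by $1_e-\frac14$ when $e$ is crossed with its white end on the left.

For $a=1$, the height has a curved limit shape inside the arctic circle and Gaussian free field fluctuations [CEP96, BG18]. For fixed $a<1$, a flat **gas facet** with exponentially decaying correlations occupies a macroscopic central region [CJ16, DK21]. The fluctuations around the facet [BN25] and along its boundary [CDF26] have been determined.

We ask how the first picture turns into the second. As $a\to1$, the facet has diameter of order $n(1-a)$, and its correlation length is of order $1/(1-a)$. These agree when $1-a$ is of order $n^{-1/2}$. Bain singled out this window. She found the asymptotics of the inverse Kasteleyn matrix for pairs of nearby vertices [Bai23a], and studied two-point functions at mesoscopic distance numerically [Bai23b]. To our knowledge, the scaling limit of the height function in the window has remained open. We determine it.

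**Theorem 1.1.** *Suppose that $\sqrt n\,(1-a_n)\to2M\in(0,\infty)$. Place $x\in\mathbb Z^2$ at*
$$z=\frac{x_1+ix_2-(1+i)n}{2\sqrt n}\in\mathbb C .$$
*Then $h_n$, modulo additive constants, converges in law and in all moments to a random distribution $\varphi_M$. The field $\varphi_M-\frac1\pi\operatorname{Im}z^2$ is the free-fermion sine-Gordon field, in Coleman form, with complex mass*
$$m(z)=Me^{-2i\operatorname{Im}z^2}.\tag{1.1}$$
*It is not Gaussian.*

The precise statements are Theorems 1.3 and 1.4 and Proposition 1.5. No centring of $h_n$ is needed.

**Heuristics.** This paragraph is not used in the proofs. Near the centre, the uniform limit shape is the saddle $\frac1\pi\operatorname{Im}z^2$, which is of order one precisely on the scale $\sqrt n$. The two-periodic weights favour one value of the height modulo $1$, and act as a potential proportional to $M\cos 2\pi h$. Writing $h=\frac1\pi\operatorname{Im}z^2+\phi$ turns this potential into $\operatorname{Re}\big(m(z)e^{-2\pi i\phi}\big)$.

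**Relation with earlier work.** Near-critical dimers in the plane were studied by Chhita [Chh12] and Mason [Mas22], and in Temperleyan domains by Berestycki and Haunschmid-Sibitz [BHS22]. We take our main idea from Berestycki, Mason and Rey [BMR26]. They treat the inverse Kasteleyn matrix as a discrete massive holomorphic function, whose limit is the Green function of a Dirac operator with a complex, position-dependent mass. The phase of the mass records the deterministic part of the height. They then read off the sine-Gordon field in its fermionic, or Coleman, form.

Their theorem concerns bounded Temperleyan domains and does not apply here. In our setting the boundary lies at infinity in the limit, and its effect survives as the factor $e^{z^2}$ in (1.10) below. We replace their regularity theory by an exact formula. That formula is the genus one case of a result of Boutillier and de Tilière [BdT24] for Fock's weights [Foc15, BCdT23]; we include a short proof. The use of perturbed determinants for Laplace transforms of the height follows Dubédat [Dub15].

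### 1.2 Elliptic weights

Fix reals $p_1<p_2<p_3<p_4<p_1+2\pi$ and put $\zeta_j=e^{ip_j}$. Indices are read modulo $4$. Let $2\pi\varpi_j$ be the length of the counterclockwise arc from $\zeta_j$ to $\zeta_{j+1}$, and assume that $\varpi_j<\frac12$ for all $j$. For $t\in\mathbb R$ and $x\in\mathbb Z^2$, set
$$D(x)=\big(\lfloor x_1/2\rfloor,\lceil x_2/2\rceil,-\lceil x_1/2\rceil,-\lfloor x_2/2\rfloor\big),\qquad \sigma_x=t+\sum_jD_j(x)p_j,\qquad Z_x=\sum_jD_j(x)\zeta_j .$$
The entries of $D(x)$ sum to $1$, $-1$ or $0$ according as $x$ is black, white or a face. The map $Z$ is an isoradial embedding, with area $\mathcal A=\sum_j\sin2\pi\varpi_j$ per white vertex.

Given a white vertex $w$, let $f_1,\dots,f_4$ be the faces to its east, north, west and south. Let $wb_j$ be the edge separating $f_j$ from $f_{j+1}$; we say that it has *type* $j$. Then $D(f_j)=D(w)+\mathbf 1_j$ and $D(b_j)=D(w)+\mathbf 1_j+\mathbf 1_{j+1}$.

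For $q=e^{-T}\in(0,1)$, we use the theta functions
$$\theta(u)=2\sin\frac u2\prod_{k\ge1}(1-2q^{2k}\cos u+q^{4k}),\qquad \vartheta(u)=\prod_{k\ge1}(1-2q^{2k-1}\cos u+q^{4k-2}).$$
Fock's Kasteleyn matrix is
$$K(w,b_j)=\frac{\theta(p_{j+1}-p_j)}{\vartheta(\sigma_{f_j})\,\vartheta(\sigma_{f_{j+1}})}.\tag{1.2}$$
Only the edges of type $4$ have a negative entry, and every face has one edge of each type. So $K$ is a Kasteleyn matrix for the weights $|K|$. We write $K_n$ for its restriction to the Aztec diamond. The height now increases by $1_e-\varpi_j$ from $f_j$ to $f_{j+1}$. At $q=0$ we obtain the critical isoradial matrix $K^0$.

The chords $[\zeta_1,\zeta_3]$ and $[\zeta_2,\zeta_4]$ cross. Hence there is a unique $\nu\in\mathbb R^4$ with
$$\nu_1,\nu_3>0>\nu_2,\nu_4,\qquad \nu_1+\nu_3=1=-\nu_2-\nu_4,\qquad \sum_j\nu_j\zeta_j=0 .$$
Put $\kappa=\sum_j\nu_j\zeta_j^2$. It is nonzero, because the matrix $(\zeta_j^k)_{-1\le k\le2}$ is invertible. Adding a constant to all the $p_j$ does not change the weights, so we may assume that $\kappa>0$. We rescale the graph by
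$$\varepsilon=(2n\kappa)^{-1/2},\qquad z_x=\varepsilon\big(Z_x-n(\zeta_1-\zeta_4)\big).$$
The origin corresponds to the point $x\approx2n(\nu_3,-\nu_2)$, which is inside the diamond. We regard $h_n$ as a function on $\mathbb C$ that is constant on each face.

**Standing assumption.** The angles are fixed, $t=t_n$ is arbitrary, and $q=q_n$ satisfies $q/\varepsilon\to M\in(0,\infty)$.

To recover Theorem 1.1, take $p_j=(j-1)\pi/2$ and $t=-\pi/2$. Then $\vartheta(\sigma_f)=\vartheta(\pi/2)$ on the faces with even coordinates. On the face $(2k-1,2l-1)$ it equals $\vartheta(\pi)$ if $k+l$ is even, and $\vartheta(0)$ otherwise. So (1.2) gives the two-periodic weights with
$$a=\vartheta(0)/\vartheta(\pi)=1-4q+O(q^2),$$
and every $a\in(0,1)$ arises in this way. Here $Z_x=x_1+ix_2$, $\kappa=2$ and $\varepsilon=1/(2\sqrt n)$. For generic angles, the weights are quasi-periodic.

### 1.3 Scaling limit for the inverse Kasteleyn matrix

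All continuum kernels are $2\times2$ matrices indexed by signs $\tau,\tau'\in\{+,-\}$. The massless kernel is
$$S^0(z,z')=\frac1\pi\operatorname{diag}\Big(\frac1{z-z'},\frac1{\bar z-\bar z'}\Big).$$
For $z-z'=re^{i\alpha}$, the constant-mass kernel is given in terms of Bessel functions by
$$B(z,z')=\frac{2M}\pi\begin{pmatrix}e^{-i\alpha}K_1(2Mr)&K_0(2Mr)\\K_0(2Mr)&e^{i\alpha}K_1(2Mr)\end{pmatrix}.$$
Let $\ell(\alpha)$ be the line $\operatorname{Re}s=\alpha$, oriented upwards. Define
$$E(s,z)=\exp\Big(M(ze^{-is}+\bar ze^{is})-\tfrac12M^2\cos2s\Big),$$
$$R_{\tau\tau'}(z,z')=\frac{M\tau\tau'}{4\pi^2}\int_{\ell(\pi)-\ell(0)}ds\int_{\ell(\frac{3\pi}2)-\ell(\frac\pi2)}ds'\;\frac{e^{-i(\tau s+\tau's')/2}}{\sin\frac{s-s'}2}\,\frac{E(s,z)}{E(s',z')}.\tag{1.3}$$
The integrand is $2\pi$-periodic and decays doubly exponentially. So $R$ is smooth on $\mathbb C^2$. Finally, put $\hat S=B+R$.

Let $G^0$ be the inverse of $K^0$ in the whole plane that vanishes at infinity.

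**Theorem 1.2.** *Uniformly for $(z_b,z_w)$ in compact subsets of $\mathbb C^2$ away from the diagonal,*
$$K_n^{-1}(b,w)=\frac\varepsilon2\sum_{\tau,\tau'}e^{i(\tau\sigma_b-\tau'\sigma_w)/2}\,\hat S_{\tau\tau'}(z_b,z_w)+o(\varepsilon).\tag{1.4}$$
*Uniformly on all compact subsets of $\mathbb C^2$,*
$$K_n^{-1}(b,w)=G^0(b,w)+O\big(\varepsilon(1+|\log|z_b-z_w||)\big).\tag{1.5}$$

### 1.4 Scaling limit for the height function

Every $g\in C_c^\infty(\mathbb C)$ with integral zero can be written as $g=\operatorname{div}v$, for a smooth compactly supported vector field $v$. We view $v$ as a complex function and set $V=\frac i2\operatorname{diag}(v,-\bar v)$. For a kernel $F$, write
$$W_k[F](z_1,\dots,z_k)=\operatorname{tr}\big[F(z_1,z_2)V(z_2)\cdots F(z_k,z_1)V(z_1)\big].$$
With all integrals taken with respect to area, define
$$C_1=\int\operatorname{tr}\big[R(z,z)V(z)\big],\tag{1.6}$$
$$C_2=-\frac1{2\pi^2}\iint g(z)g(z')\log|z-z'|-\iint\big(W_2[\hat S]-W_2[S^0]\big),\tag{1.7}$$
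$$C_k=(-1)^{k-1}(k-1)!\int W_k[\hat S],\qquad k\ge3.\tag{1.8}$$
These integrals converge absolutely, since $\hat S-S^0$ has only a logarithmic singularity.

**Theorem 1.3.** *For every such $g$, uniformly for $\varrho$ in some complex neighbourhood of $0$,*
$$\log\mathbb E\,e^{\varrho\langle h_n,g\rangle}\longrightarrow\sum_{k\ge1}\frac{C_k\varrho^k}{k!}.\tag{1.9}$$
*There is a random distribution $\varphi_M$, defined modulo constants, with these cumulants. For any finite family of test functions with integral zero, the variables $\langle h_n,g\rangle$ converge to $\langle\varphi_M,g\rangle$ jointly in law and in all moments.*

The limit depends on $M$ only, and not on the angles or on $t_n$.

### 1.5 Identification with the sine-Gordon model

Write $z_+=z$ and $z_-=\bar z$. We make the change of gauge
$$S_{\tau\tau'}(z,z')=e^{-z_\tau^2}\,\hat S_{\tau\tau'}(z,z')\,e^{(z'_{\tau'})^2}.\tag{1.10}$$
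With $m$ as in (1.1), consider the Dirac operator
$$\mathcal D=\begin{pmatrix}\bar\partial&m\\\bar m&\partial\end{pmatrix}.$$

**Theorem 1.4.** *For each $z'$, the matrix $S(\cdot,z')$ is the unique solution of $\mathcal DS=\delta_{z'}\mathrm{Id}$ in $\mathbb C$ that tends to $0$ at infinity. Formulas (1.7) and (1.8) hold with $S$ in place of $\hat S$, and*
$$C_1=\big\langle\tfrac1\pi\operatorname{Im}z^2,g\big\rangle+\int\operatorname{tr}\big[(S-S^0)(z,z)V(z)\big].\tag{1.11}$$

Only the diagonal entries of $S-S^0$ enter (1.11), and these are continuous.

Thus the derivatives of $\varphi_M-\frac1\pi\operatorname{Im}z^2$ have the correlations of the currents of a Dirac fermion with mass $m$. This is the Coleman form of the sine-Gordon field, as in [BMR26]. Our identification is in this sense. We do not construct the bosonic functional integral for the mass (1.1); for constant mass, see [BW24]. Solutions with a quadratic phase of this kind also appear in Bukhgeim's work on inverse problems [Buk08].

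The family $(\varphi_M)$ interpolates between the saddle and the facet.

**Proposition 1.5.**

1. *For every $M>0$, the field $\varphi_M$ is non-Gaussian on every open set.*
2. *As $M\to0$, it converges to $\frac1\pi\operatorname{Im}z^2$ plus a Gaussian field with covariance $-\frac1{2\pi^2}\log|z-z'|$.*
3. *If $M\ge1$ and $|\operatorname{Re}z|,|\operatorname{Im}z'|\le M/2$, then*
$$|R(z,z')|\le C\exp\big(2M(|\operatorname{Re}z|+|\operatorname{Im}z'|)-M^2\big).$$
*In particular, the mean slope of $\varphi_M$ is $O(e^{-2\eta M^2})$ on the square $|\operatorname{Re}z|+|\operatorname{Im}z|\le(\frac12-\eta)M$.*

Section 2 proves the exact formula. Section 3 proves Theorems 1.2 and 1.3, and Section 4 proves Theorem 1.4 and Proposition 1.5. The constants $c,C>0$ never depend on $n$ or $t$.

## 2 Discrete massive holomorphic functions and the exact inverse

### 2.1 Functions in the kernel of the Kasteleyn matrix

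The function $\theta$ is odd and $2\pi$-antiperiodic, and $\vartheta$ is even and $2\pi$-periodic. The product formulas give
$$\theta(u+iT)=iq^{-1/2}e^{-iu/2}\vartheta(u),\qquad\vartheta(u+iT)=ie^{-iu/2}\theta(u).\tag{2.1}$$
So both functions are multiplied by $-q^{-1}e^{-iu}$ under $u\mapsto u+2iT$. Let $\mathbb T=\mathbb C/(2\pi\mathbb Z+2iT\mathbb Z)$. It follows that
$$\vartheta(u-y_1)\vartheta(u-y_2)\prod_p\theta(u-p)^{k_p}\ \text{ is meromorphic on $\mathbb T$ if }\ \sum_pk_p=-2,\quad y_1+y_2+\sum_pk_p\,p=0.\tag{2.2}$$
Put $c_0=\theta'(0)=1+O(q^2)$ and
$$\psi_b(u)=\vartheta(u-\sigma_b)\prod_k\theta(u-p_k)^{-D_k(b)},\qquad\psi^*_w(u)=\vartheta(u+\sigma_w)\prod_k\theta(u-p_k)^{D_k(w)} .$$
By (2.2), every product $\psi_b\psi_w^*$ is meromorphic on $\mathbb T$. Its poles are among the $p_k$.

Part (b) of the next lemma is the exact massive Cauchy–Riemann equation of the model.

**Lemma 2.1.**

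(a) *The function $c_0K(w,b_j)\psi_{b_j}\psi^*_w$ has simple poles at $p_j$ and $p_{j+1}$, with residues $-1$ and $+1$, and no other poles.*

(b) *We have $\sum_bK(w,b)\psi_b(u)=0$ for all $w$ and $u$.*

(c) *The kernel $H(b,w)=c_0\,1_{\{b\text{ lies above }w\}}\operatorname{Res}_{p_3}\psi_b\psi_w^*$ satisfies $KH=\mathrm{Id}$ in the whole plane.*

*Proof.* We have
$$\psi_{b_j}\psi_w^*=\frac{\vartheta(u-\sigma_w-p_j-p_{j+1})\,\vartheta(u+\sigma_w)}{\theta(u-p_j)\,\theta(u-p_{j+1})},$$
which gives (a). Hence $\psi_w^*\sum_bK(w,b)\psi_b$ has no poles on $\mathbb T$, and is constant. It vanishes at the zero $u=iT-\sigma_w$ of $\psi_w^*$. This proves (b).

By (b), $(KH)(w',w)=0$ unless $w$ and $w'$ lie in the same row. In that case $(KH)(w',w)$ is the residue at $p_3$ of $Y\psi_w^*$, where $Y=c_0\sum K(w',b)\psi_b$, summed over the two upper neighbours of $w'$. By (a), the only poles of $Y\psi_{w'}^*$ are simple poles at $p_1$ and $p_3$, and the residue at $p_3$ is $1$. This settles the case $w=w'$.

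Suppose that $w=w'+(2k,0)$. On the real axis, $\psi_w^*/\psi_{w'}^*$ has the same zeros and poles as $(\theta(u-p_1)/\theta(u-p_3))^k$. If $k<0$, then $Y\psi_w^*$ has no pole at $p_3$. If $k>0$, then $p_3$ is its only pole, so the residue there vanishes. ∎

Let $L$ be an upward vertical cycle of $\mathbb T$ with real part in $(p_2,p_3)$. Define
$$G^{\rm gas}(b,w)=H(b,w)+\frac{c_0}{2\pi i}\int_L\psi_b\psi_w^*\,du .$$
By Lemma 2.1, $KG^{\rm gas}=\mathrm{Id}$.

The vector $N=D(b)-D(w)$ satisfies $N_1+N_3=N_2+N_4=1$. So there is a unique $j$ with $N_j,N_{j+1}\ge1$, and $p_j,p_{j+1}$ are the only poles of $\psi_b\psi_w^*$. When $b$ lies above $w$, the term $H$ has the effect of moving $L$ across $p_3$. In all four cases for $j$, we obtain the local formula of [BCdT23]:
$$G^{\rm gas}(b,w)=\frac{c_0}{2\pi i}\int_{\operatorname{Re}u=\alpha}\psi_b\psi_w^*\,du,\tag{2.3}$$
where $\alpha$ is any point of the open arc from $p_{j+1}$ to $p_j$ that contains the other two angles.

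**Lemma 2.2.** *Let $\Lambda=\vartheta'/\vartheta$. Then*
$$K(w,b_j)G^{\rm gas}(b_j,w)=\varpi_j+\frac T\pi\big(\Lambda(\sigma_{f_{j+1}})-\Lambda(\sigma_{f_j})\big).$$

*Proof.* By Lemma 2.1(a),
$$c_0K\psi_{b_j}\psi_w^*=\frac{\theta'}\theta(u-p_{j+1})-\frac{\theta'}\theta(u-p_j)+\text{const}.$$
Evaluating at $u=iT-\sigma_w$ and using (2.1), we find that the constant is $\Lambda(\sigma_{f_{j+1}})-\Lambda(\sigma_{f_j})$. The map $y\mapsto\int_y^{y+2iT}\theta'/\theta$ has derivative $-i$ on $(0,2\pi)$. Now integrate as in (2.3). ∎

### 2.2 The inverse Kasteleyn matrix of the Aztec diamond

Set
$$\Phi(u)=\Big(\frac{\theta(u-p_1)}{\theta(u-p_4)}\Big)^n,\qquad\chi=t+n(p_1-p_4),\qquad\mathcal C(u)=\frac{c_0\,\vartheta(u+\chi)}{\vartheta(\chi)\,\theta(u)},$$
$$\Psi_{bw}(u,u')=\psi_b(u)\Phi(u)\;\mathcal C(u-u')\;\frac{\psi^*_w(u')}{\Phi(u')}.$$
By (2.2), $\Psi_{bw}$ is meromorphic on $\mathbb T$ in each variable. Its residue at $u=u'$ is $\psi_b\psi_w^*(u')$.

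**Proposition 2.3.** *Let $L_1,\dots,L_4$ be disjoint, simple, piecewise smooth loops on $\mathbb T$, homologous to the upward vertical cycle. Assume that $L_j$ meets the real circle only at $p_j$. Then $K_n^{-1}=G^{\rm gas}+R_n$, where*
$$R_n(b,w)=\frac{c_0}{(2\pi i)^2}\int_{L_3-L_1}du\int_{L_4-L_2}du'\;\Psi_{bw}(u,u').$$

*Proof.* The orders of vanishing at $(p_1,p_2,p_3,p_4)$ are
$$(n-k,\,-l,\,k,\,l-n-1)\quad\text{for }\psi_b\Phi,\quad b=(2k,2l-1),$$
$$(k-n-1,\,l,\,-k,\,n-l)\quad\text{for }\psi^*_w/\Phi,\quad w=(2k-1,2l).$$
Let $w$ lie in the diamond, and let $b=(2k,2l-1)$ with $0\le k\le n$ and $0\le l\le n+1$. Put
$$I(b,w)=\operatorname{Res}_{u'=p_3}\operatorname{Res}_{u=p_2}\Psi_{bw},\qquad G=c_0I+H .$$

If $l=0$, there is no pole at $u=p_2$, so $G=0$. If $l=n+1$, the only poles in $u$ are $p_2$ and $u'$. Then $I=-\operatorname{Res}_{p_3}\psi_b\psi_w^*$, and again $G=0$. These two rows contain all the neighbours that the white vertices of the diamond are missing. Lemma 2.1(b) and (c) therefore give $K_nG=\mathrm{Id}$.

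Now let $L_2^+$ be $L_2$ pushed slightly to the right. As a function of $u'$, $\operatorname{Res}_{u=p_2}\Psi_{bw}$ has poles only at $p_1,p_2,p_3$. Thus its residue at $p_3$ is $\frac1{2\pi i}$ times its integral over $L_4-L_2^+$.

The annulus bounded by $L_3-L_1$ contains $p_2$ and $L_2^+$, but not $L_4$. Hence, for $u'\in L_4\cup L_2^+$,
$$\operatorname{Res}_{u=p_2}\Psi_{bw}=\frac1{2\pi i}\int_{L_3-L_1}\Psi_{bw}\,du-1_{\{u'\in L_2^+\}}\,\psi_b\psi_w^*(u').$$
It follows that
$$c_0I=R_n+\frac{c_0}{2\pi i}\int_{L_2^+}\psi_b\psi_w^* .$$
In the double integral we moved $L_2^+$ back to $L_2$, which crosses no pole. In the single integral, $L_2^+$ may be replaced by $L$. ∎

### 2.3 Coordinates near the shrinking oval

Write $u=s+iT$ and $u'=s'+iT$, with $|\operatorname{Im}s|,|\operatorname{Im}s'|\le T$. Let $Q(x)=(n,0,0,-n)-D(x)$. By (2.1),
$$\psi_b(u)\psi_w^*(u')\frac{\Phi(u)}{\Phi(u')}=q\,\theta(s-\sigma_b)\,\theta(s'+\sigma_w)\prod_k\frac{\vartheta(s-p_k)^{Q_k(b)}}{\vartheta(s'-p_k)^{Q_k(w)}}.\tag{2.4}$$
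Each factor on the right is replaced by its conjugate when $s$ and $s'$ are conjugated. So it suffices to make estimates for $\operatorname{Im}s\ge0$. There we use the variable $\omega=qe^{-is}$, which satisfies $q\le|\omega|\le1$. The product formulas give
$$\vartheta(s-p_k)=(1-\omega\zeta_k)\Big(1-\frac{q^2\bar\zeta_k}\omega\Big)\big(1+O(q^2|\omega|)\big),\qquad\theta(s)=2\sin\frac s2\,\big(1+O(q|\omega|)\big).\tag{2.5}$$
For fixed $s$, they give
$$\log\vartheta(s)=-2q\cos s-q^2\cos2s+O(q^3).\tag{2.6}$$
We will also use the identity
$$4\sin\frac{s-\sigma_b}2\,\sin\frac{s'+\sigma_w}2=-\sum_{\tau,\tau'}\tau\tau'\,e^{-i(\tau s+\tau's')/2}\,e^{i(\tau\sigma_b-\tau'\sigma_w)/2}.\tag{2.7}$$

## 3 Scaling limit of the inverse Kasteleyn matrix and height function

Throughout this section, $z_b$ and $z_w$ stay in a fixed compact set.

### 3.1 The gas part

The standard integral for the Bessel functions, taken along $\ell(\arg(z-z')+\pi)$, gives
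$$B_{\tau\tau'}(z,z')=-\frac{M\tau\tau'}{\pi i}\int_{\ell(\alpha)}e^{-i(\tau+\tau')s/2}\,\frac{E(s,z)}{E(s,z')}\,ds.\tag{3.1}$$
By Cauchy's theorem, this holds for every $\alpha$ with $\operatorname{Re}((z-z')e^{-i\alpha})<0$.

**Lemma 3.1.** *Estimate (1.5) holds with $G^{\rm gas}$ in place of $K_n^{-1}$. Estimate (1.4) holds for $G^{\rm gas}$ with $B$ in place of $\hat S$, and for $G^0$ with $S^0$ in place of $\hat S$. Moreover,*
$$|G^0(b,w)|\le C/|Z_b-Z_w| .$$

*Proof.* Let $N$ and $j$ be as in (2.3). Then $|N|\asymp|Z_b-Z_w|$, so $q|N|\le C$. For the purpose of choosing $\alpha$, lift the angles so that $p_j<p_{j+1}<p_{j+2}<p_{j+3}<p_j+2\pi$. Fix
$$\alpha\in\Big(\frac{p_{j+1}+p_{j+3}}2,\ \frac{p_j+p_{j+2}}2+\pi\Big).$$
This interval is nonempty and lies in the arc allowed in (2.3). Our choice ensures that
$$\cos(\alpha-p_{k+2})>\cos(\alpha-p_k),\qquad k=j,j+1 .$$
So for $\omega=re^{-i\alpha}$ with $0\le r\le1$, we have $|1-\omega\zeta_{k+2}|\le e^{-cr}|1-\omega\zeta_k|$ for these two values of $k$. Since $N_{k+2}=1-N_k$,
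$$\Pi(\omega):=\prod_k(1-\omega\zeta_k)^{-N_k}\quad\text{satisfies}\quad|\Pi(\omega)|\le Ce^{-c|N|r}.\tag{3.2}$$

Insert (2.4), (2.5) and (2.7) into (2.3). The two halves of the contour give conjugate contributions, so
$$G^{\rm gas}=\frac1\pi\operatorname{Re}\int_q^1\Big(-\omega e^{i(\sigma_b-\sigma_w)/2}+O(q)\Big)\,\Pi(\omega)\,\Big(1+O\big(|N|q^2/r\big)\Big)\frac{dr}r .$$
By (3.2), this equals
$$-\frac1\pi\operatorname{Re}\Big[e^{i(\sigma_b-\sigma_w)/2}\int_0^{e^{-i\alpha}}\Pi(\omega)\,d\omega\Big]+O\Big(q\Big(1+\log_+\frac1{q|N|}\Big)\Big).\tag{3.3}$$

The main term of (3.3) is the limit of $G^{\rm gas}(b,w)$ as $q\to0$ with $b,w$ fixed. It is therefore an inverse of $K^0$. It is $O(1/|N|)$ by (3.2). By the uniqueness of the decaying inverse [Ken02], it equals $G^0$. This proves the first and the last claims.

Near $0$ we have $\Pi(\omega)=\exp\big(\omega(Z_b-Z_w)+O(|N||\omega|^2)\big)$. By dominated convergence, the integral in (3.3) is $-(1+o(1))/(Z_b-Z_w)$ as $|N|\to\infty$. This gives the claim for $G^0$.

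Finally, suppose that $|z_b-z_w|\ge c$, so that $q|N|\asymp1$. By (2.5) and (3.2), the integrand of (2.3), divided by $q$, is at most $C\exp(|\operatorname{Im}s|-ce^{|\operatorname{Im}s|})$. For fixed $s$, (2.6) gives
$$\prod_k\vartheta(s-p_k)^{-N_k}=\frac{E(s,z_b)}{E(s,z_w)}+o(1).$$
Dominated convergence, together with (2.7) and (3.1), completes the proof. ∎

### 3.2 The double integral (proof of Theorem 1.2)

Let
$$U(\omega)=\sum_k\nu_k\log|1-\omega\zeta_k| .$$
Near $0$ we have $U(\omega)=-\frac\kappa2\operatorname{Re}\omega^2+O(|\omega|^3)$.

**Lemma 3.2.** *There are simple, piecewise smooth arcs $\Gamma_j$ from $0$ to $\bar\zeta_j$ with the following properties.*

- *They lie in the open unit disc apart from the endpoints $\bar\zeta_j$, and they meet each other only at $0$.*
- *On $\Gamma_j$ we have $(-1)^jU(\omega)\ge c|\omega|^2$.*
- *Near $0$, the arc $\Gamma_j$ coincides with the half-axis $\pm(-i)^{j-1}\mathbb R_+$, where the sign does not depend on $j$.*

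*Proof.* Since $\sum\nu_k=0$, the function $U$ is invariant under reflection in the unit circle. So the circle is invariant under the gradient flow of $U$. The differential $\partial U$ has four simple poles on the sphere, hence exactly two zeros. These are $0$ and $\infty$.

The two descending lines from the saddle $0$ start in the real directions and stay in the disc. They must end at the sinks $\bar\zeta_1,\bar\zeta_3$. Likewise, the two ascending lines start in the imaginary directions and end at $\bar\zeta_2$ or $\bar\zeta_4$.

If the two descending lines had the same endpoint, they would enclose an ascending line, which could then not reach its endpoint. The same holds with the roles exchanged. So each $\bar\zeta_j$ is reached exactly once, and planarity fixes the cyclic order. The lines are level curves of the harmonic conjugate of $U$, so they are smooth up to their endpoints.

Finally, straighten the four lines in a small neighbourhood of $0$, staying inside sectors where the required inequality holds. ∎

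Let $L_j$ be the image of $\Gamma_j\cap\{|\omega|\ge q\}$ in the $s$ variable, together with its complex conjugate. These loops satisfy the hypotheses of Proposition 2.3. Their mutual distances on $\mathbb T$ are bounded below.

Apart from pieces of bounded length where $|\operatorname{Im}s|\ge T-C$, the loop $L_j$ coincides with $\ell((j-1)\pi/2)$, or with its translate by $\pi$. In the second case both $L_3-L_1$ and $L_4-L_2$ change sign. So both cases lead to the contours in (1.3).

**Lemma 3.3.** *Uniformly on compact subsets of $\mathbb C^2$, including the diagonal,*
$$R_n(b,w)=\frac\varepsilon2\sum_{\tau,\tau'}e^{i(\tau\sigma_b-\tau'\sigma_w)/2}R_{\tau\tau'}(z_b,z_w)+o(\varepsilon).$$

*Proof.* For $x=b$ or $x=w$, we have $\sum_kQ_k(x)\zeta_k=-z_x/\varepsilon$. Also $Q_1+Q_3=n+O(1)$ and $Q_2+Q_4=-n+O(1)$. Since $\zeta_1-\zeta_3$ and $\zeta_2-\zeta_4$ are linearly independent over $\mathbb R$, it follows that
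$$Q(x)=n\nu+O(\sqrt n).$$
We have $nq^3\to0$ and $n\kappa q^2\to M^2/2$. So for fixed $s$, (2.6) gives
$$\prod_k\vartheta(s-p_k)^{Q_k(x)}=E(s,z_x)\,(1+o(1)).$$
For fixed $s,s'$ on the contours, we also have $\mathcal C(s-s')\to1/(2\sin\frac{s-s'}2)$. By (2.4) and (2.7), it only remains to dominate the integrand.

Consider the three factors in the first formula of (2.5), raised to the powers $Q_k(b)$ and multiplied over $k$. The third contributes $\exp O(nq^2)$. Since $\sum\nu_k\bar\zeta_k=0$ and $q^2/|\omega|\le q$, the second contributes $\exp O(nq^2+\sqrt n\,q)$. Both are bounded above and below.

For the first factor, note that on each $\Gamma_j$,
$$\sum_k\big|\log|1-\omega\zeta_k|\big|\le C\big(|\omega|+|U(\omega)|\big).$$
Hence, on $\Gamma_1\cup\Gamma_3$ and for large $n$,
$$\prod_k|1-\omega\zeta_k|^{Q_k(b)}\le\exp\Big(\frac n2U(\omega)+C\sqrt n\,|\omega|\Big)\le Ce^{-cn|\omega|^2}\le C\exp\big(-ce^{2\operatorname{Im}s}\big).$$
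The same bound holds on $\Gamma_2\cup\Gamma_4$ for the product with exponents $-Q_k(w)$.

Next, $|\theta(s-\sigma_b)|\le Ce^{|\operatorname{Im}s|/2}$, and similarly for $s'$. Finally, $|\mathcal C|$ is a function on $\mathbb T$. For $|\operatorname{Im}u|\le T$ it is at most $C/|\sin(u/2)|$. So it is bounded on our contours. Dominated convergence now applies. ∎

Proposition 2.3 and Lemmas 3.1 and 3.3 prove Theorem 1.2.

### 3.3 Convergence of the height function (proof of Theorem 1.3)

We use one known result about the critical model. The kernel $G^0$ defines a determinantal Gibbs measure, under which the rescaled height converges, with its moments, to $1/\sqrt\pi$ times the Gaussian free field [dT07]. In particular,
$$\operatorname{Var}^0\langle h,g\rangle\longrightarrow-\frac1{2\pi^2}\iint g(z)g(z')\log|z-z'| .\tag{3.4}$$
The way $g$ is discretised does not matter here. Indeed, the bound on $G^0$ shows that a height difference over $O(1/\varepsilon)$ steps has variance $O(1/\varepsilon)$. So changing $g$ by $O(\varepsilon)$ changes $\langle h,g\rangle$ by $O(\sqrt\varepsilon)$ in $L^2$.

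Write $G=K_n^{-1}$ and $X=\langle h_n,\operatorname{div}v\rangle$. For an edge $e=wb_j$, let $c_e$ be minus the flux of $v$ through $e$ from $f_j$ to $f_{j+1}$, and let $\varpi_e=\varpi_j$. The divergence theorem in each face gives
$$X=\sum_ec_e(1_e-\varpi_e),\qquad c_e=\varepsilon\operatorname{Im}\big(\bar v(z_w)(\zeta_j+\zeta_{j+1})\big)+O(\varepsilon^2).$$
Put $A^0(e)=K^0(e)c_e$.

**Step 1: averaging over the lattice.** Set
$$Y_{\tau'\tau}(w)=\sum_jA^0(w,b_j)\,e^{i(\tau\sigma_{b_j}-\tau'\sigma_w)/2}.$$
We have $K^0(w,b_j)e^{i(p_j+p_{j+1})/2}=-i(\zeta_{j+1}-\zeta_j)$. Moreover,
$$\sum_j(\zeta_j+\zeta_{j+1})(\zeta_{j+1}-\zeta_j)=0,\qquad\sum_j(\bar\zeta_j+\bar\zeta_{j+1})(\zeta_{j+1}-\zeta_j)=2i\mathcal A .$$
Therefore $Y_{\tau\tau}(w)=2\varepsilon\mathcal A\,V_{\tau\tau}(z_w)+O(\varepsilon^2)$.

For $\tau'=-\tau$, up to $O(\varepsilon^2)$, the quantity $Y_{\tau'\tau}(w)$ is $\varepsilon e^{i\tau\sigma_w}$ times a continuous function of $z_w$. Along a row, $\sigma_w$ has constant increment $p_1-p_3\notin2\pi\mathbb Z$, so these terms average to zero. Thus, for continuous $F$,
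$$\frac\varepsilon2\sum_wF(z_w)Y_{\tau'\tau}(w)\longrightarrow1_{\{\tau=\tau'\}}\int FV_{\tau\tau}.\tag{3.5}$$
The same holds for continuous functions of several variables, with one factor $Y$ for each variable.

**Step 2: the determinant.** Let $A(e)=K(e)(e^{\varrho c_e}-1)$, which equals $\varrho A^0(e)+O(\varepsilon^2)$. By Kasteleyn's theorem,
$$\mathbb E\exp\Big(\varrho\sum_ec_e1_e\Big)=\det(1+GA).$$
Only the black vertices near the support of $v$ contribute to this determinant. On that set, (1.5) and Lemma 3.1 give $|GA|\le C|\varrho|P$ entrywise, where
$$P(b,b')=\frac{\varepsilon^2}{\varepsilon+|z_b-z_{b'}|}.$$
The row sums of $P$ are bounded, and
$$P^2(b,b')\le C\varepsilon^2\big(1+|\log(\varepsilon+|z_b-z_{b'}|)|\big),\qquad P^3(b,b')\le C\varepsilon^2 .$$
Hence $\operatorname{Tr}P^2=O(\log\frac1\varepsilon)$, and $\operatorname{Tr}P^k\le C^k$ for $k\ge3$.

For small $|\varrho|$, we may therefore expand the logarithm of the determinant. Write $\pi_e=K(e)G(b,w)$ for the probability of the edge $e=wb$. Then
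$$\log\mathbb Ee^{\varrho X}=\varrho\,\mathbb EX+\frac{\varrho^2}2\Big(\sum_e\pi_ec_e^2-\operatorname{Tr}(GA^0)^2\Big)+\sum_{k\ge3}\frac{(-1)^{k-1}\varrho^k}k\operatorname{Tr}(GA^0)^k+O\Big(\varepsilon\log\frac1\varepsilon\Big).\tag{3.6}$$
The terms of the series are bounded by $(C|\varrho|)^k$, so we can pass to the limit term by term.

**Step 3: higher cumulants.** Fix $k\ge3$ and $r>0$. By the bound on $P^2$, the terms of $\operatorname{Tr}(GA^0)^k$ in which two consecutive edges are within distance $r$ contribute $O(r\log\frac1r)$ as $n\to\infty$. Remove them with a continuous cutoff. In the remaining sum, insert (1.4) and apply (3.5). Letting $r\to0$, we obtain
$$\operatorname{Tr}(GA^0)^k\longrightarrow\int W_k[\hat S].$$

**Step 4: the variance.** Letting $q\to0$ in Lemma 2.2 shows that $\varpi_e$ is the probability of $e$ under the critical measure. Thus
$$\operatorname{Var}^0\langle h,g\rangle=\sum_e\varpi_ec_e^2-\operatorname{Tr}(G^0A^0)^2 .$$
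By (1.5), $\pi_e=\varpi_e+O(\varepsilon\log\frac1\varepsilon)$.

Consider $\operatorname{Tr}(GA^0)^2-\operatorname{Tr}(G^0A^0)^2$. By (1.5), a pair of edges at distance $r$ contributes at most
$$\frac{C\varepsilon^4\,(1+|\log(\varepsilon+r)|)}{\varepsilon+r}.$$
This singularity is integrable. The argument of Step 3 shows that the difference of traces converges to $\iint(W_2[\hat S]-W_2[S^0])$. By (3.4), the bracket in (3.6) converges to $C_2$.

**Step 5: the mean.** By Proposition 2.3 and Lemma 2.2,
$$\mathbb EX=\frac T\pi\big\langle\Lambda(\sigma_\cdot),g\big\rangle+\sum_{e=wb}c_eK(e)R_n(b,w).$$
The first term is $O(qT)$, which tends to $0$. By Lemma 3.3 and (3.5), the second converges to $C_1$. This proves (1.9).

Convergence of Laplace transforms near $0$ implies convergence in law and in moments. Joint convergence follows from linearity in $g$. The quantities $C_1$ and $C_2$ are continuous in $v$. So Minlos' theorem, applied to the gradient of the field, realises the limit as a random distribution modulo constants. ∎

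## 4 Identification with the sine-Gordon model

### 4.1 The Dirac Green function (proof of Theorem 1.4)

**The equation.** We have $\bar\partial_zE=Me^{is}E$ and $\partial_zE=Me^{-is}E$. Differentiating (1.3) and (3.1), we find that away from $z'$,
$$\bar\partial\hat S_{+\tau'}+M\hat S_{-\tau'}=0,\qquad\partial\hat S_{-\tau'}+M\hat S_{+\tau'}=0 .$$
Since $\hat S-S^0$ has only a logarithmic singularity, the source at $z'$ is $\delta_{z'}\mathrm{Id}$. As $m=Me^{\bar z^2-z^2}$, the change of gauge (1.10) gives $\mathcal DS=\delta_{z'}\mathrm{Id}$.

**The cumulants.** Because $V$ is diagonal, the gauge factors cancel in $W_k$. Also, $B_{++}-S^0_{++}$ tends to $0$ on the diagonal. Hence
$$R_{++}(z,z)=\frac{2z}\pi+(S-S^0)_{++}(z,z),$$
and the conjugate identity holds for the entry $--$. Finally,
$$\big\langle\tfrac1\pi\operatorname{Im}z^2,\operatorname{div}v\big\rangle=\frac i\pi\int(zv-\bar z\bar v).$$
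This proves (1.11).

**Decay.** Fix $z'$, $\tau$ and $\tau'$. We claim that
$$\hat S_{\tau\tau'}(z,z')=O\big(|e^{z^2}|/|z|\big)\qquad\text{as }z\to\infty .\tag{4.1}$$
Translating $s$ and $s'$ by $\pi$ shows that $\hat S_{\tau\tau'}(-z,-z')=-\tau\tau'\hat S_{\tau\tau'}(z,z')$. So we may assume that $y=\operatorname{Im}z\ge0$. Put
$$\rho(s)=\frac{e^{-i(\tau+\tau')s/2}}{E(s,z')},\qquad J(s)=\frac1{2\pi i}\int_{\ell(\frac{3\pi}2)-\ell(\frac\pi2)}\frac{e^{-i(\tau s+\tau's')/2}}{2\sin\frac{s-s'}2\;E(s',z')}\,ds' .$$
Then
$$\hat S_{\tau\tau'}=-\frac{M\tau\tau'}{\pi i}\Big[\int_{\ell(\alpha)}\rho(s)E(s,z)\,ds+\int_{\ell(\pi)-\ell(0)}J(s)E(s,z)\,ds\Big].\tag{4.2}$$

The function $J$ is bounded. This is immediate when $s$ is at distance at least $\pi/16$ from the two lines of integration. Otherwise, shift the nearby line by $\pi/8$ away from $s$. This is allowed because $1/E(s',z')$ decays doubly exponentially in that strip.

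We now use the variable $\lambda=\frac M2e^{-is}$, and write $\lambda'=M^2/(4\lambda)$. Then $|ds|=|d\lambda|/|\lambda|$ and
$$E(s,z)=\exp\big(z^2-(\lambda-z)^2+2\bar z\lambda'-\lambda'^2\big).$$
The reflection $s\mapsto\bar s$ becomes inversion in the circle $|\lambda|=M/2$, and it preserves $|E|$. The function $J$ is holomorphic off the imaginary $\lambda$-axis. By the residue theorem, its boundary values there satisfy $J_{\rm left}-J_{\rm right}=-\rho$.

Let $y_0=\max(y,M+1)$, and let $\gamma$ be the upward segment from $iM^2/(4y_0)$ to $iy_0$. The second contour in (4.2) is the real $\lambda$-axis, run from right to left. Deform it, separately in the two upper quadrants, to the line $\operatorname{Im}\lambda=y_0$ and the inverse of that line. The jump of $J$ produces the extra term $-\int_\gamma\rho E\,ds$.

Deform the first contour in (4.2), symmetrically under the inversion, to the union of three pieces: the segment $\gamma$, the ray $\{iy_0-r\bar z/|z|:r\ge0\}$, and the inverse of that ray. The two integrals over $\gamma$ cancel. It remains to bound the integrals over the line and the ray, since their inverses satisfy the same bounds.

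On the line, write $\lambda=\operatorname{Re}z+r+iy_0$ with $r\in\mathbb R$. Then $|\lambda|\ge1$ and $|z|/|\lambda|\le C(1+|r|)$. The integral is therefore at most
$$\frac{C|e^{z^2}|}{|z|}\int_{\mathbb R}e^{-r^2+C|r|}\,dr .$$

On the ray, for large $z$,
$$|\rho E|\le C|\lambda|\exp\big(-2y^2+C|z|-r|z|\big).$$
Since $-2y^2=\operatorname{Re}z^2-|z|^2$, this contribution is much smaller than the right side of (4.1). This proves (4.1), and hence $S(z,z')=O(1/|z|)$.

**Uniqueness.** Suppose that $\mathcal Df=0$ and that $f=(f_+,f_-)$ tends to $0$ at infinity. By ellipticity, $f$ is smooth. Fix $z'$ and $\tau$, and set
$$F_+(z)=S_{+\tau}(iz,z'),\qquad F_-(z)=iS_{-\tau}(iz,z').$$
Since $m(iz)=\bar m(z)$, away from $-iz'$ we have $\bar\partial F_+=\bar mF_-$ and $\partial F_-=mF_+$. Taking the source into account,
$$\bar\partial(F_+f_+)+\partial(F_-f_-)=c_\tau\,f_\tau(-iz')\,\delta_{-iz'},\qquad|c_\tau|=1 .$$
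Integrate over a large disc. As $F=O(1/|z|)$ and $f\to0$, the boundary term tends to $0$. Hence $f_\tau(-iz')=0$ for all $z'$ and $\tau$. ∎

### 4.2 From the saddle to the facet (proof of Proposition 1.5)

**Part 1.** Suppose that the fourth cumulant vanishes for all $v$ supported in some open set. Polarise (1.8), using four vector fields with disjoint supports. Multiplying each of them by a phase separates the choices of signs. It follows that for distinct $z_1,\dots,z_4$ in the set, and $(\tau_1,\dots,\tau_4)=(+,+,-,-)$,
$$\sum_\varsigma\prod_{k=1}^4\hat S_{\tau_k\tau_{\varsigma(k)}}(z_k,z_{\varsigma(k)})=0,\tag{4.3}$$
where $\varsigma$ runs over the six cyclic permutations.

Take $z_k=z_0+ry_k$ and let $r\to0$. Then
$$\hat S_{\tau\tau}(z_k,z_l)=S^0_{\tau\tau}(z_k,z_l)+O(1),\qquad\hat S_{\tau,-\tau}(z_k,z_l)=\beta_\tau-\frac{2M}\pi\log|y_k-y_l|+O(r).$$
Here $\beta_\tau=\frac{2M}\pi\log\frac1r+O(1)$ does not depend on $k$ and $l$.

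The two cycles in which the signs alternate contribute $O(\log^4r)$. In the sum of the other four, the terms in $\beta_+\beta_-$ cancel. So the left side of (4.3) equals
$$\frac{2M(\beta_++\beta_-)}{\pi^3r^2\,(y_1-y_2)(\bar y_3-\bar y_4)}\,\log\frac{|y_1-y_3||y_2-y_4|}{|y_1-y_4||y_2-y_3|}+O(r^{-2}).$$
For generic $y_k$ and small $r$, this is nonzero. This contradicts (4.3).

**Part 2.** Substitute $\lambda=\frac M2e^{-is}$ and $iy=\frac M2e^{-is'}$ in (1.3). By dominated convergence, as $M\to0$,
$$R_{++}(z,z')\longrightarrow\frac1{\pi^2}\iint_{\mathbb R^2}\frac{e^{2z\lambda-\lambda^2-2iz'y-y^2}}{\lambda-iy}\,d\lambda\,dy=\frac{e^{z^2-z'^2}-1}{\pi(z-z')} .$$
To check the equality, note that both sides are entire and vanish when $z'=-z$. Moreover, $\frac12(\partial_z+\partial_{z'})$ sends both to $\frac1\pi e^{z^2-z'^2}$.

The entry $R_{--}$ is the conjugate of $R_{++}$. For $\tau=-\tau'$, the first fraction in (1.3) is bounded by $2$, so $R_{\tau\tau'}=O(M\log^2M)$. Also $B\to S^0$. Thus $S\to S^0$. On compact sets, $\hat S-S^0=O(1+|\log|z-z'||)$ uniformly in $M\le1$.

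Consequently $C_1\to\langle\frac1\pi\operatorname{Im}z^2,g\rangle$, and $C_2$ tends to the first term of (1.7). For $k\ge3$, the cumulant $C_k$ tends to a multiple of $\int W_k[S^0]$.

This integral vanishes, because the sum of $\prod_l(z_l-z_{\varsigma(l)})^{-1}$ over cyclic permutations $\varsigma$ is zero for $k\ge3$. Indeed, inserting $z_k$ between two consecutive points $z,z'$ of a cycle multiplies the product by $(z-z_k)^{-1}-(z'-z_k)^{-1}$. These factors telescope around the cycle.

**Part 3.** Let $s$ lie on $\ell(0)$ or $\ell(\pi)$, with $y=\operatorname{Im}s$. For $|\operatorname{Re}z|\le M/2$,
$$\log|E(s,z)|\le2M|\operatorname{Re}z|\cosh y-\tfrac12M^2\cosh2y\le2M|\operatorname{Re}z|-\tfrac12M^2-M^2(\cosh y-1).$$
The same bound holds for $-\log|E(s',z')|$ on the other two lines, with $|\operatorname{Im}z'|$ in place of $|\operatorname{Re}z|$. Inserting both bounds into (1.3) gives the estimate on $R$. By (1.6), $\mathbb E\,\partial\varphi_M(z)=-\frac i2R_{++}(z,z)$, which gives the last claim. ∎
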